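\documentclass{article}
\usepackage{amsmath,amssymb}
\title{Syzygies of general abelian varieties of type $(d_1,\ldots,d_g)$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defin}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\RR{{\bf R}}
\def\CC{{\bf C}}
\def\F{{\cal F}}
\def\G{{\cal G}}
\def\J{{\cal J}}
\def\N{{\cal N}}
\def\Te{{\cal O}}
\def\tr{\mathop{\rm tr}}
\def\qed{\hspace{\fill}$\rule{2mm}{2mm}$}

\begin{document}

\maketitle

{\bf Abstract:} Let $L$ be a polarization of type $(d_1,\ldots,d_g)$ on an abelian variety. If $h^0(L)<(q/(q-1))^g$, a dimension count shows that the section ring of $L$ needs a generator of degree $q$. We prove a converse, for all the syzygies of order at most $p$, when the abelian variety is general. It loses only a factor polynomial in $g$, and it holds for every type in which $d_g$ exceeds a constant depending on $p$. In particular, property $N_p$ requires about $2^g$ sections whatever $p$ is. The earlier bounds were at least $(p+2)^g$.

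\section{Introduction}

Let $A$ be a complex abelian variety of dimension $g$ and let $L$ be an ample line bundle of type $D=(d_1,\ldots,d_g)$. Put $V=H^0(L)$ and $\chi=\dim V=d_1\cdots d_g$. The minimal free resolution of $\bigoplus_k H^0(L^k)$ over $Sym\,V$ is described by the groups $K_{p,q}(L)$, the homology of
$$
\Lambda^{p+1}V\otimes H^0(L^{q-1})\longrightarrow \Lambda^{p}V\otimes H^0(L^{q})\longrightarrow \Lambda^{p-1}V\otimes H^0(L^{q+1}).
$$
The bundle $L$ has Pareschi's property $N_p^r$ when $K_{i,k}(L)=0$ for $i\leq p$ and $k\geq r+2$. The case $r=0$ is property $N_p$. Thus $N_0$ is projective normality, and $N_1$ adds that the ideal of $A$ is generated by quadrics. We ask how many sections are needed for these properties. The closest earlier results are these:

\begin{enumerate}

\item The power $L^{p+3}$ always satisfies $N_p$ (see \cite{pa}). For $p\geq 1$ so does $L^{p+2}$, if $|L|$ has no fixed divisor (see \cite{pp2}).

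\item On a surface, a very ample bundle of type $(1,d)$ satisfies $N_0$ exactly when $d\geq 7$ (see \cite{la}, \cite{f1}). For higher syzygies of surfaces see \cite{kl}, \cite{ro}, \cite{lsw}.

\item Suppose that $(A,L)$ is general, of any dimension.

\begin{enumerate}

\item If $\chi>2^{2g-1}$ then $L$ satisfies $N_0$ (see \cite{i2}).

\item If $\chi>(4(p+2)g)^g/(2\,g!)$ then $L$ satisfies $N_p$ (see \cite{lpp}, and \cite{ji} for improvements).

\item If $D=(1,\ldots,1,d)$ and $d\geq \sum_{i=0}^g(p+2)^i$ then $L$ satisfies $N_p$ (see \cite{i1}). For $p=0$ this is sharp, and it proves a conjecture of Fuentes Garc\'{\i}a \cite{f2}.

\end{enumerate}

\end{enumerate}

The best of the bounds in arbitrary dimension come from the basepoint-freeness threshold $\beta(L)$ of \cite{jp}: by \cite{ca}, $N_p$ holds if $\beta(L)<1/(p+2)$. Since $\beta(L)\geq \chi^{-1/g}$, this criterion says nothing when $\chi\leq (p+2)^g$. We show that the true rate of growth does not depend on $p$, and we find it for every row of the resolution.

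\begin{teo}\label{main}
For every $p\geq 0$ there is a constant $C=C(p)$ with the following property. Let $g\geq 1$ and $q\geq 2$, and let $D$ be a type such that
$$
d_g\geq C \qquad\mbox{and}\qquad \chi\geq C\,g^{C}\left(\frac{q}{q-1}\right)^g .
$$
Then a general $(A,L)$ of type $D$ has $K_{i,k}(L)=0$ for all $i\leq p$ and $k\geq q$.
\end{teo}

The base $q/(q-1)$ is optimal. If $\chi<(q/(q-1))^g$, then $V\otimes H^0(L^{q-1})$ has smaller dimension than $H^0(L^q)$, so $K_{0,q}(L)\neq 0$ for every $(A,L)$. Some hypothesis on $d_g$ is also needed, because the type $(2,4,\ldots,4)$ has $\chi=4^g/2$ and never satisfies $N_0$ (see \cite{ru}).

\begin{cor}\label{np}
For every $p$ there is a constant $C$ such that, for a general $(A,L)$ of any dimension and any type with $d_g\geq C$:
\begin{enumerate}
\item $L$ satisfies $N_p$ if $\chi\geq Cg^C2^g$.
\item $L^2$ satisfies $N_p$ if $\chi\geq Cg^C$.
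\item $L^3$ satisfies $N_p$.
\end{enumerate}
\end{cor}

The constant in Theorem \ref{main} does not depend on $q$. So we also learn the shape of the resolution far below the range of projective normality.

\begin{cor}\label{height}
Let $C=C(p)$ be as in Theorem \ref{main}. Let $(A,L)$ be general of type $(1,\ldots,1,d)$ with $Cg^C<d\leq e^{g/2}$. Let $r_p$ be the largest $k$ such that $K_{i,k}(L)\neq 0$ for some $i\leq p$. Then
$$
\left\lfloor \frac{g}{\log d}\right\rfloor\leq r_p\leq \left\lceil \frac{g}{\log d-\log (Cg^C)}\right\rceil .
$$
\end{cor}

Our constants are large, so the gain over the earlier bounds appears when $g$ is large compared with $p$. We do not determine the polynomial factor. We also leave open the types with $d_g<C$, such as the cube of a principal polarization.

In Section \ref{prelim} we reduce the theorem to an upper bound for the number of theta functions on a power $A^j$ which vanish whenever one of the $j$ coordinates is an $m$-torsion point. We get this bound by sending $g-1$ periods to infinity, one after another, until only an elliptic curve remains. At each step the vanishing conditions are replaced by their initial terms. In Section \ref{families} we show that these initial terms obey a monotone rule, so that the $j$ coordinates can interact in only a bounded number of steps. This is why $p$ affects the polynomial factor and not the exponential one. In Section \ref{counting} we count the conditions that survive, and in Section \ref{theta} we carry out the degeneration.

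Several ingredients come from earlier work. The use of diagonals in $A^{j+1}$ goes back to Green \cite{gr}, and we follow \cite{lpp}. The passage from one twist to all twists by a small change of the polarization is taken from \cite{pp3} and \cite{jp}. Degenerations with an elliptic abelian part were used in \cite{dhs} to study very ampleness. The integers $N_t$ of Section \ref{counting} play the role of the degrees along Ito's flags of abelian subvarieties in \cite{i1}, \cite{i2}.

\section{Preliminaries.}\label{prelim}

A coherent sheaf $\G$ on an abelian variety is $IT(0)$ if $H^i(\G\otimes P)=0$ for all $i>0$ and all $P\in Pic^0$. It is $GV$ if, for each $i>0$, the set of $P$ with $H^i(\G\otimes P)\neq 0$ has codimension at least $i$. If the pull-back of $\G$ by an isogeny is $IT(0)$, then so is $\G$.

\begin{teo}\label{gv}
The tensor product of a $GV$ sheaf and an ample line bundle is $IT(0)$.
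\end{teo}
{\bf Proof:} This is a particular case of \cite{pp3}, Proposition 3.1. \qed

\medskip

From now on we fix $n=p+1$ and $\kappa=n+2$. If $Q$ is a square matrix and $S$ is a set of indices, then $Q_S$ is the corresponding principal submatrix and $S^c$ is the complement of $S$. We write $Q[x]=x^TQx$.

Let $1\leq j\leq n$ and let $Q$ be a positive definite symmetric integer matrix of size $j$. If $H$ is the hermitian form of $L$, we denote by $L_Q$ any line bundle on $A^j$ with hermitian form $\sum Q_{ik}H(z_i,z_k')$. It is ample, and $h^0(L_Q)=(\det Q)^g\chi^j$.

For $m\geq 1$ let $A[m]$ be the group of $m$-torsion points. Let $\J_m={\cal I}_{A[m]}^{\boxtimes j}$ be the ideal of the points of $A^j$ having some coordinate in $A[m]$. Writing ${\cal I}_{A[m]}=\Te_A-\Te_{A[m]}$ in each factor, we get
\begin{equation}\label{euler}
\chi(\J_m\otimes L_Q)=\sum_{S\subset\{1,\ldots,j\}}(-1)^{|S|}\prod_{t=1}^g e_t(S),
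\end{equation}
where
$$
e_t(S)=m^{2|S|}\,d_t^{\,j-|S|}\det Q_{S^c}.
$$

\begin{defin}
Put $R=m^2Q^{-1}$. The pair $(m,Q)$ is $\lambda$-bounded if the eigenvalues of $R$ lie in $[1,\kappa)$ and $R_{ii}<\lambda$ for all $i$.
\end{defin}

If $(m,Q)$ is $\lambda$-bounded then so is $(m,Q_S)$. Indeed, the eigenvalues of $Q_S$ lie between the extreme eigenvalues of $Q$, and $(Q_S)^{-1}\leq (Q^{-1})_S$.

We will work under the hypothesis
\begin{equation}\label{hyp}
\lambda\in \left[1,\tfrac85\right]\cup\left[2,\tfrac{12}5\right],\qquad d_g\geq C_0,\qquad \chi\geq C_0\,g^{C_0}\lambda^g,
\end{equation}
where $C_0=C_0(n)$ is the constant of Proposition \ref{count}. Sections \ref{families}, \ref{counting} and \ref{theta} prove the following statement.

\begin{prop}\label{key}
Assume (\ref{hyp}) and let $(m,Q)$ be $\lambda$-bounded. Then there are a pair $(A,L)$ of type $D$ and a choice of $L_Q$ such that $h^0(\J_m\otimes L_Q)\leq\chi(\J_m\otimes L_Q)$.
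\end{prop}

\section{Initial terms of families of subtori.}\label{families}

In this section $I$ is a set with at most $n$ elements, $R$ is any real symmetric matrix indexed by $I$ with eigenvalues in $[1,\kappa]$, and $u\in\RR^I$. For $\eta\in\Z^I$ we put
$$
E_u(\eta)=R[\eta]+2\,u\cdot\eta .
$$

A {\em family} on $I$ is a collection $\F$ of nonempty subsets of $I$ such that every set containing a member is a member. For $S\subset I$ consider the ideal of Laurent polynomials
$$
{\mathfrak a}(S)=\bigcap_{S'\in\F,\ S'\subset S}(w_i-1:\ i\in S')\ \subset\ \CC[w_i^{\pm1}:\ i\in I].
$$

\begin{defin}
A witness for $S$ is an element of ${\mathfrak a}(S)$ with constant term $1$ whose other monomials $w^\eta$ all satisfy $E_u(\eta)<0$. We denote by $\F^u$ the collection of sets which have no witness.
\end{defin}

A witness for $S$ is a witness for its subsets, and $1$ is a witness for every $S\notin\F$. Hence $\F^u$ is a family contained in $\F$.

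The ideal ${\mathfrak a}(S)$ is graded by the exponents of the variables outside $S$. So a witness for $S$ can always be taken in the variables of $S$. In particular, whether $S\in\F^u$ depends only on $R_S$, on $(u_i)_{i\in S}$ and on the members of $\F$ contained in $S$.

We say that $\F$ {\em ignores} $i$ if $S\in\F$ implies $S\setminus\{i\}\in\F$. Put $c=(3\kappa n)^n$.

\begin{lemma}\label{ignore}
Let $i\in I$.
\begin{enumerate}
\item If $\F$ ignores $i$, then $\F^u$ ignores $i$.
\item If $|u_i|>R_{ii}/2$ and $\F^u=\F$, then $\F$ ignores $i$.
\item If $|u_i|>c$, then $\F^u$ ignores $i$.
\end{enumerate}
\end{lemma}
{\bf Proof:} In case 1 we have ${\mathfrak a}(S)={\mathfrak a}(S\setminus\{i\})$ for all $S$, and the claim follows.

When $u_l\neq0$, put $G_l=1-w_l^{-{\rm sgn}(u_l)}$. In case 2, suppose that $S\in\F$ and $S\setminus\{i\}\notin\F$. Then every member of $\F$ inside $S$ contains $i$. Since $R_{ii}-2|u_i|<0$, the polynomial $G_i$ is a witness for $S$. This contradicts $\F^u=\F$.

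In case 3, let $c_k=(3\kappa n)^k$. One of the $n$ intervals $(c_k,c_{k+1}]$, $0\leq k<n$, contains no $|u_l|$. Fix such a $k$ and let $T=\{l:|u_l|>c_{k+1}\}$, so that $i\in T$. Suppose that $S\setminus\{i\}$ has a witness. Then $S\setminus T$ has a witness $F$ in the variables of $S\setminus T$. Each exponent $\eta$ of $F$ satisfies $|\eta|^2\leq R[\eta]\leq -2u\cdot\eta$, so $|\eta|\leq 2\sqrt n\,c_k$.

The product $F\prod_{l\in S\cap T}G_l$ has constant term $1$. It lies in ${\mathfrak a}(S)$, because a subset of $S$ either meets $T$ or lies in $S\setminus T$. If $\theta\neq 0$ is an exponent of $\prod G_l$, then
$$
E_u(\eta+\theta)\leq E_u(\eta)+4\kappa nc_k+\kappa n-2c_{k+1}<0 .
$$
So the product is a witness for $S$. \qed

\medskip

We now define
$$
\mu(\F)=\sum_{S\subset I,\ S\notin\F}(-1)^{|I\setminus S|}.
$$
This number is zero if $\F$ ignores some index. The next lemma will show that the degeneration preserves the Euler characteristic.

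\begin{lemma}\label{mu}
If $E_u$ is injective on $\Z^I$, then $\sum_{\eta\in\Z^I}\mu(\F^{u+R\eta})=\mu(\F)$.
\end{lemma}
{\bf Proof:} By Lemma \ref{ignore}, only the finitely many $\eta$ with $|u+R\eta|_\infty\leq c$ contribute. Order the monomials by the value of $E_u$. We have
$$
E_{u+R\eta}(\theta)=E_u(\eta+\theta)-E_u(\eta).
$$
So $S\notin\F^{u+R\eta}$ if and only if $w^\eta$ is the largest monomial of some element of ${\mathfrak a}(S)$.

Let $U=\{\eta:E_u(\eta)<\rho\}$, with $\rho$ so large that $U$ contains all the contributing $\eta$. Let $\CC^U$ be the span of the corresponding monomials. Then the sum in the statement equals
\begin{equation}\label{dims}
\sum_{S\subset I}(-1)^{|I\setminus S|}\dim\left({\mathfrak a}(S)\cap\CC^U\right).
\end{equation}

Take any pair $(R_0,u_0)$, where now $E_{u_0}$ need not be injective. Choose $\rho$ which is not a value of $E_{u_0}$, and such that $U$ contains all $\eta$ with $|u_0+R_0\eta|_\infty\leq c+1$. The same set $U$ then serves for all pairs near $(R_0,u_0)$. By (\ref{dims}), the sum takes a single value on the nearby pairs with $E_u$ injective. These pairs are dense in the connected space of all pairs, so the sum does not depend on $(R,u)$.

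We may thus take $R=Id$ and $u$ generic with $|u_i|<1/2$. The products $\prod_{\eta_i\neq0}(w_i^{\eta_i}-1)$ form a basis of the Laurent ring, with largest monomials $w^\eta$. The ideal $(w_i-1:i\in S')$ is spanned by those for which ${\rm supp}\,\eta$ meets $S'$. It follows that
$$
\F^{u+\eta}=\{S:\ S\setminus{\rm supp}\,\eta\in\F\}.
$$
For $\eta=0$ this is $\F$. For $\eta\neq0$ it ignores the indices in ${\rm supp}\,\eta$. \qed

\section{Counting admissible vectors.}\label{counting}

A {\em form of level $t$} is a linear form $\ell_t(x)=x_t+\sigma(x_1,\ldots,x_{t-1})$. Put $K=2^n$. Let $v$ be a real matrix of size $j\times(g-1)$, and suppose that forms $\ell_1,\ldots,\ell_t$ of levels $1,\ldots,t$ are given.

\begin{defin}
Let $x\in(v_{i1},\ldots,v_{it})+\Z^t$. A level $s\leq t$ is exceptional for $x$ if $|d_s\ell_s(x)|>\lambda/2$. The vector $x$ is admissible if it has at most $K$ exceptional levels and $|d_s\ell_s(x)|\leq c$ for all $s\leq t$. We denote by $X_{i,t}$ the set of admissible vectors.
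\end{defin}

We want to choose the forms so that these sets are small. We need a standard second moment estimate.

\begin{lemma}\label{arcs}
Let $Y_1,\ldots,Y_r\subset\RR^t$ be finite sets, each contained in a coset of $\Z^t$. Let $0<\rho\leq4/5$ and $b=20000\,r$. There is a rational linear form $\sigma$ such that, for each $k$, every closed arc of length $\rho$ in $\RR/\Z$ contains $\sigma(x)$ for at most $\sqrt\rho\,|Y_k|+b/\sqrt\rho$ elements $x\in Y_k$.
\end{lemma}
{\bf Proof:} Translating $Y_k$ only rotates the arcs, so we may assume $Y_k\subset\Z^t$. Choose the coefficients of $\sigma$ and a constant $\theta$ independently and uniformly in $\RR/\Z$. The values $\sigma(x)+\theta$ are uniform and pairwise independent.

Cut the circle into $h=\lceil40/\rho\rceil$ equal pieces and put $y=|Y_k|$. Count the points of $Y_k$ sent to each piece. The sum of the squares of the deviations of these counts from $y/h$ has mean at most $y$. So, with probability at least $1/2$, for every $k$ each piece receives at most $y/h+\sqrt{2ry}$ points. We choose such a pair $(\sigma,\theta)$ sending no point to an end of a piece. A small perturbation then makes $\sigma$ rational.

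An arc of length $\rho$ meets at most $\rho h+2\leq43$ pieces. So it receives at most $1.05\,\rho y+43\sqrt{2ry}$ points. The first term is at most $0.95\sqrt\rho\,y$, and the second is at most $0.05\sqrt\rho\,y+b/\sqrt\rho$. \qed

\begin{prop}\label{count}
There is a constant $C_0=C_0(n)$ such that, under (\ref{hyp}), the following holds. One can choose rational forms $\ell_1,\ldots,\ell_{g-1}$, with $\ell_t$ depending only on the first $t-1$ columns of $v$, so that $\kappa\,|X_{i,g-1}|<d_g$ for all $i$ and all $v$.
\end{prop}
{\bf Proof:} Put $G=g(2cg)^K$ and $\pi_t=\prod_{s\leq t}(d_s/\lambda)$. We take $C_0$ so large that (\ref{hyp}) gives $\pi_g\geq\kappa^2G^6$.

We first describe a choice of forms which does not depend on $v$. Let
$$
N_0=1,\quad N_t=\left\lfloor\frac{\lambda N_{t-1}}{d_t}\right\rfloor+1,\quad k_t(x)=\sum_{s\leq t}N_{s-1}x_s,\quad \ell_t=\frac{k_t}{N_{t-1}}.
$$
We count the $x\in X_{i,t}$ with a prescribed set of exceptional levels. There are at most $g^K$ such sets. The number $k_s(x)$ lies in a fixed interval. Its length is less than $N_s$ if $s$ is not exceptional, and less than $2cN_s$ if it is. There are $N_t$ possibilities for $k_t(x)$ modulo $N_t$, and $k_{s+1}(x)$ determines $k_s(x)$ modulo $N_s$. The numbers $k_s(x)$ determine $x$. Descending from $s=t$ to $s=1$ we obtain $|X_{i,t}|\leq(2cg)^KN_t$.

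From $\pi_tN_t\leq\pi_{t-1}N_{t-1}+\pi_t$ we get $\pi_tN_t\leq\pi_0+\cdots+\pi_t$. Since the $d_s$ do not decrease, $\pi_s\leq\max(1,\pi_t)$ for $s\leq t$. Therefore
\begin{equation}\label{first}
|X_{i,t}|\leq G\max(1,1/\pi_t)\qquad\mbox{for }t\leq g-1 .
\end{equation}
We distinguish two cases.

\begin{enumerate}

\item Suppose that $d_g>\kappa G$. We use these forms at all levels. Since $1/\pi_{g-1}\leq d_g/\pi_g<d_g/(\kappa G)$, the result follows from (\ref{first}).

\item Suppose that $d_g\leq\kappa G$. Let $t_0<g$ be the largest index with $\pi_{t_0}\leq\kappa G$. Then $d_{t_0+1}>\lambda$ and $\pi_{t_0}\geq\pi_{t_0+1}/d_g>1$. We use the above forms up to level $t_0$, so that $|X_{i,t_0}|\leq G$.

For $t>t_0$ put $\rho_t=\lambda/d_t$. The integer $d_t$ is larger than $\lambda$, so the restriction on $\lambda$ in (\ref{hyp}) gives $\rho_t\leq4/5$. Moreover
$$
\prod_{t_0<t<g}\rho_t=\frac{\pi_{t_0}}{\pi_{g-1}}\leq\frac{\kappa^2G^2}{\pi_g}\leq G^{-4}.
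$$

Let $f(x)$ be the number of exceptional levels of $x$. At level $t$ we apply Lemma \ref{arcs}, with $\rho=\rho_t$, to the at most $n(K+1)$ sets $\{x\in X_{i,t-1}:f(x)=k\}$. We take $\ell_t=x_t+\sigma$.

Given an interval of length $\rho_t$, a vector $x\in X_{i,t-1}$ has at most one extension with $\ell_t$ in that interval. It has one exactly when $\sigma(x)$ lies in a certain arc of length $\rho_t$. The extensions for which $t$ is not exceptional correspond to one such interval. The other admissible ones are covered by $2c$ such intervals.

Fix $\varepsilon\in(0,1)$ with $1+2c\varepsilon\leq(5/4)^{1/4}$, and put $\Psi_t=\sum_{x\in X_{i,t}}\varepsilon^{f(x)}$. Then
\begin{align*}
\Psi_t&\leq(1+2c\varepsilon)\left(\sqrt{\rho_t}\,\Psi_{t-1}+(K+1)\,b/\sqrt{\rho_t}\right)\\
&\leq\rho_t^{1/4}\,\Psi_{t-1}+2(K+1)\,b\sqrt{d_g}.
\end{align*}
We iterate from $\Psi_{t_0}\leq G$. The initial term contributes at most $1$, and the other terms are bounded by a geometric series of ratio $(4/5)^{1/4}$. Hence $|X_{i,g-1}|\leq\varepsilon^{-K}\Psi_{g-1}\leq C_1\sqrt{d_g}$, where $C_1$ depends only on $n$. It suffices to take $C_0>\kappa^2C_1^2$. \qed

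\end{enumerate}

\section{Degeneration of theta functions.}\label{theta}

In this section we prove Proposition \ref{key}. We assume (\ref{hyp}), we fix a $\lambda$-bounded pair $(m,Q)$, and $R=m^2Q^{-1}$. We regard $D$ as a diagonal matrix.

\subsection{The equations.}

Let $\Omega$ be a real positive definite symmetric matrix of size $g$. Let
$$
A=\CC^g/(\imath\,\Z^g\Omega+\Z^gD),
$$
with its standard polarization of type $D$. We write vectors as rows, so a point of $A^j$ is represented by a $j\times g$ matrix $Z$. For $j\times g$ matrices we put
$$
\|x\|^2=\tr(x^TR^{-1}x\,\Omega),\qquad \langle x,Z\rangle=\tfrac1m\tr(x^TQZ).
$$

Fix a real $j\times g$ matrix $\alpha$ whose entries, together with $1$, are linearly independent over $\Q$. Let $\alpha_t$ be its columns, and put
$$
P_t=\alpha_t+\frac m{d_t}Q^{-1}\Z^j,\qquad P=P_1\times\cdots\times P_g.
$$
The set $P_t/m\Z^j$ has $d_t^{\,j}\det Q$ elements. To a function $\gamma$ on $P/m\Z^{j\times g}$ we attach the series
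$$
\vartheta_\gamma(Z)=\sum_{v\in P}\gamma(v)\exp\left(-\pi\|v\|^2+2\pi\imath\langle v,Z\rangle\right).
$$
These are classical theta functions with a real characteristic (see \cite{bl}, Chapters 3 and 8). The map $\gamma\mapsto\vartheta_\gamma$ is an isomorphism onto $H^0(L_Q)$, for a choice of $L_Q$ determined by $\alpha$.

We regard $\Z^S$ as a subgroup of $\Z^j$. If $y=(y_t)$ is a sequence of vectors of $\Z^S$, we denote by $\hat y$ the matrix with columns $Ry_t/d_t$.

\begin{lemma}\label{fourier}
Let $S\subset\{1,\ldots,j\}$ and let $\nu$ be a real $j\times g$ matrix with rows $\nu_i$. Then $\vartheta_\gamma$ vanishes on the set
$$
\{Z:\ Z_i\in\tfrac1m(\imath\,\nu_i\Omega+\Z^gD)\mbox{ for }i\in S\}
$$
if and only if, for all $v\in P$,
$$
\sum_{y\in(\Z^S)^g}\gamma(v+\hat y)\exp\left(-\pi\|v+\nu+\hat y\|^2\right)=0 .
$$
\end{lemma}
{\bf Proof:} Completing the square gives
$$
\vartheta_\gamma\left(Z+\tfrac{\imath}{m}\nu\Omega\right)=e^{\pi\|\nu\|^2}\sum_{v\in P}\gamma(v)\exp\left(-\pi\|v+\nu\|^2+2\pi\imath\langle v,Z\rangle\right).
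$$
By holomorphy, it is enough to test the vanishing on the group of real $Z$ whose rows in $S$ belong to $\frac1m\Z^gD$. Two elements of $P$ define the same character of this group exactly when they differ by some $\hat y$. An absolutely convergent sum of distinct unitary characters is zero only if all its coefficients are zero. \qed

\medskip

The matrices $\Omega$ are parametrized by writing $x\Omega x^T=\sum_t\omega_t\ell_t(x)^2$, where $\omega_t>0$ and $\ell_t$ is a real form of level $t$. We apply $\ell_t$ to a matrix row by row, so that $\ell_t(x)\in\RR^j$ and
$$
\|x\|^2=\sum_t\omega_t\,R^{-1}[\ell_t(x)].
$$

Choose sets $\bar P_t\subset P_t$ of representatives modulo $m\Z^j$. A {\em node of depth $t$}, for $0\leq t\leq g-1$, is an element $v\in\bar P_1\times\cdots\times\bar P_t$. Proposition \ref{count} attaches to it rational forms $\ell_1,\ldots,\ell_t$, and also $\ell_{t+1}$ if $t<g-1$. For $x\in v+\Z^{j\times t}$ we define families on $\{1,\ldots,j\}$ by
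$$
\F_0(x)=\{\mbox{all nonempty subsets}\},\qquad \F_s(x)=\F_{s-1}(x)^{u}\ \mbox{ with }\ u=d_s\ell_s(x).
$$
Here $R$ and $\ell_s$ are rational, and the entries of $x$ differ from those of $\alpha$ by rational numbers. By the choice of $\alpha$, each function $E_u$ that occurs is injective on $\Z^j$.

A {\em tail} for $v$ is any choice $\tau=(\omega_s,\ell_s)_{s>t}$ of positive numbers and real forms. For a function $\gamma$ on $\prod_{s>t}P_s/m\Z^j$ we put
$$
\Phi(\gamma;S,x,v',x')=\sum_{y}\gamma(v'+\hat y)\exp\Big(-\pi\sum_{s>t}\omega_s\,R^{-1}[\ell_s(x,x'+\hat y)]\Big).
$$
Here $y=(y_s)_{s>t}$ runs through $(\Z^S)^{g-t}$. The matrix $x$ has $t$ columns, and $v'$, $x'$ have $g-t$ columns.

\begin{defin}
$W(v,\tau)$ is the space of functions $\gamma$ such that $\Phi(\gamma;S,x,v',x')=0$ whenever
$$
x\in v+\Z^{j\times t},\quad S\in\F_t(x),\quad v'\in\prod_{s>t}P_s,\quad x'\in v'+\Z^{j\times(g-t)}.
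$$
We put $w(v)=\min_\tau\dim W(v,\tau)$.
\end{defin}

The coefficients of these linear equations are real analytic functions of $\tau$, and the tails form a connected manifold. So the minimum is attained on a dense open set.

For the empty node, a tail is the same as a matrix $\Omega$. Lemma \ref{fourier}, with $\nu$ integral, shows that
\begin{equation}\label{root}
H^0(\J_m\otimes L_Q)\subset W(\emptyset,\tau).
\end{equation}

\subsection{Sending one period to infinity.}

\begin{lemma}\label{step}
Let $1\leq t\leq g-1$ and let $v$ be a node of depth $t-1$. Then
$$
w(v)\leq\sum_{v_t\in\bar P_t}w(v,v_t).
$$
\end{lemma}
{\bf Proof:} Choose one tail $\tau=(\omega_s,\ell_s)_{s>t}$ which attains all the minima $w(v,v_t)$. Extend it to a tail $\tau_\omega$ for $v$ by adding $\omega_t=\omega$ and the form $\ell_t$ attached to $v$.

Choose in each $W(v,\tau_\omega)$ a subspace of dimension $w(v)$. Along some sequence $\omega\to\infty$ these subspaces converge in the Grassmannian. Let $\gamma=\lim\gamma_\omega$ be an element of the limit, with $\gamma_\omega\in W(v,\tau_\omega)$. It suffices to prove that $\gamma(v_t,\cdot)\in W((v,v_t),\tau)$ for each $v_t$.

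Fix one of the equations of this space, given by $(x,x_t)$, $S$, $v'$ and $x'$. Put $u=d_t\ell_t(x,x_t)$, so that $S\in\F_{t-1}(x)^u$. For $\eta\in\Z^S$ put
\begin{align*}
a_\omega(\eta)&=\Phi\big(\gamma_\omega(v_t+R\eta/d_t,\cdot);\,S,\,(x,x_t+R\eta/d_t),\,v',\,x'\big),\\
b_\omega(\eta)&=\exp\left(-\pi\omega E_u(\eta)/d_t^2\right)a_\omega(\eta).
\end{align*}
We have to show that $a_\omega(0)\to0$. The numbers $a_\omega(\eta)$ are bounded independently of $\omega$ and $\eta$. Indeed, the $\gamma_\omega$ are bounded, and so are the sums of a Gaussian over the translates of a fixed lattice.

Let $S'\in\F_{t-1}(x)$ be contained in $S$. We have
$$
R^{-1}[\ell_t(x,x_t+R\eta/d_t)]=R^{-1}[\ell_t(x,x_t)]+E_u(\eta)/d_t^2 .
$$
The sum of $b_\omega$ over a coset of $\Z^{S'}$ is a series over pairs $(\eta,y)$. Split it into cosets of $(\Z^{S'})^{g-t+1}$. By the last formula, each part is, up to a constant factor, one of the equations of $W(v,\tau_\omega)$ for $x$ and $S'$, evaluated at $\gamma_\omega$. Hence $b_\omega$ has sum zero over every coset of $\Z^{S'}$.

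The ideal $(w_i-1:i\in S')$ consists of the Laurent polynomials whose coefficients have sum zero over every coset of $\Z^{S'}$. Consider the finite dimensional space of polynomials in the variables of $S$ with exponents in $\{0\}\cup\{E_u<0\}$. Since $S$ has no witness, the constant term vanishes on the common kernel of all these coset sums. So on this space it is a finite linear combination of them.

Let $\varphi$ be the same combination of the characteristic functions of the cosets. It is a bounded function on $\Z^S$ with $\varphi(0)=1$, it vanishes where $E_u<0$, and $\sum_\eta\varphi(\eta)b_\omega(\eta)=0$. Since $E_u(\eta)\neq0$ for $\eta\neq0$, we conclude that
$$
|a_\omega(0)|\leq{\rm const}\sum_{E_u(\eta)>0}\exp\left(-\pi\omega E_u(\eta)/d_t^2\right),
$$
which tends to zero. \qed

\subsection{The remaining elliptic curve.}

Let $\F^S_t(x)$ be the family on $S$ formed by the members of $\F_t(x)$ contained in $S$. It depends only on the rows of $x$ in $S$, and it obeys the same recursion with the matrix $R_S$. We denote by $v_S$ the rows of $v$ in $S$.

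\begin{lemma}\label{admissible}
If $\mu(\F^S_t(x))\neq0$, then the row $x_i$ belongs to $X_{i,t}$ for every $i\in S$.
\end{lemma}
{\bf Proof:} By part 1 of Lemma \ref{ignore}, none of the families $\F^S_s(x)$, $s\leq t$, ignores $i$. By part 3, $|d_s\ell_s(x_i)|\leq c$ for all $s$. By part 2 and $R_{ii}<\lambda$, the family becomes strictly smaller at each exceptional level. This can happen at most $2^n=K$ times. \qed

\begin{lemma}\label{last}
If $v$ is a node of depth $g-1$, then
$$
w(v)\leq\sum_Se_g(S)\sum_{x\in v_S+\Z^{S\times(g-1)}}\mu(\F^S_{g-1}(x)).
$$
\end{lemma}
{\bf Proof:} Take the tail $\tau$ with $\omega_g=1$ and $\ell_g=x_g+\sigma$, where the coefficients of $\sigma$, together with $1$, are linearly independent over $\Q$. Let $B=\CC/(\imath\Z+d_g\Z)$. The functions on $P_g/m\Z^j$ correspond to the sections of a line bundle $\N$ on $B^j$. In terms of the principal polarization of $B$, the class of $\N$ is the matrix $d_gQ$.

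For a set of rows $x=(x_i)_{i\in S}$ put
$$
F_{S,x}=\{z\in B^j:\ z_i\in\imath\,\sigma(x_i)/m+B[m]\mbox{ for }i\in S\}.
$$
Then $\chi(F_{S,x},\N)=e_g(S)$. By Lemma \ref{fourier}, applied to $B$, the elements of $W=W(v,\tau)$ vanish on $F_{S,x}$ whenever $S\in\F^S_{g-1}(x)$.

Write $X_i=X_{i,g-1}$ and $X_S=\prod_{i\in S}X_i$. By the choice of $\sigma$, the divisors $F_{\{i\},x}$ with $x\in X_i$ are disjoint. Let $\Delta_i$ be their sum. It is the pull-back of $m^2|X_i|$ points of the $i$-th factor. We have $d_gQ\geq(m^2d_g/\kappa)\,Id$. So, by Proposition \ref{count}, the bundle $\N_S=\N(-\sum_{i\notin S}\Delta_i)$ is ample for every $S$.

Let $W_k\subset W$ be the space of sections vanishing on all the $F_{S,x}$ with $|S|>k$ and $x\in X_S$. Then $W_j=W$ and $W_{-1}=0$. Restriction embeds $W_k/W_{k-1}$ in the sum of the spaces $H^0(F_{S,x},\N_S)$ with $|S|=k$, $x\in X_S$ and $S\notin\F^S_{g-1}(x)$. By ampleness,
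$$
h^0(F_{S,x},\N_S)=\chi(F_{S,x},\N_S)=\sum_{S'\supset S}\ \sum_{x'}(-1)^{|S'\setminus S|}\,e_g(S'),
$$
where $x'\in X_{S'}$ runs through the extensions of $x$. Adding these numbers and collecting the terms of each $(S',x')$, we find
$$
\dim W\leq\sum_{S'}e_g(S')\sum_{x'\in X_{S'}}\mu(\F^{S'}_{g-1}(x')).
$$
By Lemma \ref{admissible}, this is the sum in the statement. \qed

\medskip

{\bf Proof of Proposition \ref{key}:} For $0\leq t\leq g-1$ consider the finite sum
$$
\Sigma_t(S)=\sum_{v}\ \sum_{x\in v_S+\Z^{S\times t}}\mu(\F^S_t(x)),
$$
where $v$ runs through the nodes of depth $t$. We have $\Sigma_0(S)=(-1)^{|S|}$. We claim that $\Sigma_t(S)=e_t(S)\,\Sigma_{t-1}(S)$.

Fix $v$ and $x$ at depth $t-1$. This fixes $\ell_t$. Their extensions to depth $t$ are given by the pairs $(v_t,x_t)$ with $v_t\in P_t/m\Z^j$ and $x_t\in(v_t)_S+\Z^S$. The group $\Z^S$ acts freely on these pairs by
$$
\eta\cdot(v_t,x_t)=(v_t+R\eta/d_t,\ x_t+R_S\eta/d_t).
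$$
The points $x_t$, counted with multiplicity, have density $d_t^{\,j}\det Q$ in $\RR^S$. Those of one orbit have density $d_t^{|S|}/\det R_S$. So the number of orbits is
$$
d_t^{\,j-|S|}\det Q\,\det R_S=e_t(S),
$$
by Jacobi's identity $\det Q\,\det(Q^{-1})_S=\det Q_{S^c}$. Along an orbit, $u=d_t\ell_t(x,x_t)$ runs through a coset of $R_S\Z^S$. By Lemma \ref{mu} each orbit contributes $\mu(\F^S_{t-1}(x))$, and the claim follows.

Lemmas \ref{step} and \ref{last} now give
$$
w(\emptyset)\leq\sum_Se_g(S)\,\Sigma_{g-1}(S)=\sum_S(-1)^{|S|}\prod_{t=1}^ge_t(S).
$$
We conclude by (\ref{euler}) and (\ref{root}). \qed

\section{Syzygies of general abelian varieties.}

\begin{teo}\label{vanishing}
Assume (\ref{hyp}) and let $(m,Q)$ be $\lambda$-bounded. Then $\J_m\otimes L_Q$ is $IT(0)$ for a general $(A,L)$ of type $D$.
\end{teo}
{\bf Proof:} We use induction on $j$. Choose an integer $b$ so large that
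$$
(m',Q')=(bm,(b^2-1)Q)
$$
is still $\lambda$-bounded. Put $\G=\J_{m'}\otimes L_{Q'}$.

The sheaf $\Te/\J_{m'}$ has a filtration whose quotients are exterior products of $\Te_{A[m']}$, in the factors of a nonempty set $S$, and of ${\cal I}_{A[m']}$ in the other factors. After twisting by $L_{Q'}$, such a quotient is a direct sum of sheaves of the kind in the statement, for the pair $(m',Q'_{S^c})$. If $S^c$ is empty it has finite support. By induction all these quotients are $IT(0)$ for general $(A,L)$. Hence $H^i(\G\otimes P)=0$ for all $i\geq2$ and all $P\in Pic^0(A^j)$.

The moduli space of abelian varieties of type $D$ is irreducible. By Proposition \ref{key} and semicontinuity, for general $(A,L)$ there is a $P$ with $h^0(\G\otimes P)\leq\chi(\G)$. For this $P$ we get $H^1(\G\otimes P)=0$. Thus $\G$ is $GV$, and $\G\otimes L_Q$ is $IT(0)$ by Theorem \ref{gv}. Up to an element of $Pic^0$, this last sheaf is the pull-back of $\J_m\otimes L_Q$ by the multiplication by $b$. \qed

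\medskip

{\bf Proof of Theorem \ref{main}:} Take $C=2C_0$. Then (\ref{hyp}) holds for some $\lambda$ slightly larger than $q/(q-1)$.

We first apply Theorem \ref{vanishing} with $j=m=Q=1$. It shows that the origin is not a base point of any translate of $L$, so $L$ is base point free. Let $M$ be the kernel of $V\otimes\Te_A\longrightarrow L$. It is standard that $K_{i,k}(L)=0$ if $H^1(\Lambda^{i+1}M\otimes L^{k-1})=0$ (see \cite{pa}). For $k\geq g+2$ this always holds, by the resolution of $\Lambda^{i+1}M$ with terms $\Lambda^{i+1+s}V\otimes L^{-s}$, $s\geq1$. Exterior powers are direct summands of tensor powers. So it remains to prove the finitely many vanishings
$$
H^1(M^{\otimes j}\otimes L^a)=0,\qquad 1\leq j\leq n,\quad q-1\leq a\leq g .
$$

On $A^{j+1}$, with coordinates $z_0,\ldots,z_j$, let $\cal I$ be the ideal of the union of the diagonals $\{z_0=z_i\}$. Put $\G={\cal I}\otimes(L^a\boxtimes L^{\boxtimes j})$. The direct image of $\G$ on the first factor is $M^{\otimes j}\otimes L^a$. By the Leray spectral sequence it suffices to show that $H^1(\G)=0$.

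Let $m=a+j$. Consider the isogeny $A\times A^j\longrightarrow A^{j+1}$ which sends $(x,y)$ to
$$
z_0=x-\sum_l y_l,\qquad z_i=z_0+my_i .
$$
The pull-back of $\cal I$ is $\Te_A\boxtimes\J_m$. Let $J$ be the $j\times j$ matrix with all entries equal to $1$. We have the identity of quadratic forms
$$
az_0^2+\sum_{i=1}^jz_i^2=mx^2+Q[y],\qquad Q=m^2Id-mJ .
$$
So the pull-back of $\G$ is $L^m\boxtimes(\J_m\otimes L_Q)$, up to an element of $Pic^0$.

Here $R=m^2Q^{-1}=Id+J/a$. Its eigenvalues lie between $1$ and $1+j/a<\kappa$, and its diagonal entries are $1+1/a\leq q/(q-1)<\lambda$. So $(m,Q)$ is $\lambda$-bounded. By Theorem \ref{vanishing}, $\G$ is $IT(0)$. \qed

\medskip

{\bf Proof of Corollary \ref{np}:} Apply Theorem \ref{main}, with $q=2$, to the types $D$, $2D$ and $3D$. For the last one, note that $h^0(L^3)\geq3^gd_g$ and that $Cg^C(2/3)^g$ is bounded independently of $g$. \qed

\medskip

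{\bf Proof of Corollary \ref{height}:} We have $1/q<\log(q/(q-1))<1/(q-1)$. For $q=\lfloor g/\log d\rfloor\geq2$ the first inequality gives $d<(q/(q-1))^g$, so $K_{0,q}(L)\neq0$. By the second inequality, Theorem \ref{main} applies as soon as $q-1\geq g/(\log d-\log(Cg^C))$. \qed

\end{document}
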